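\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{question}{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\ham}{\mathrm{Ham}_c}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\pf}{\noindent{\it Proof: }}
\newcommand{\cqfd}{\hfill$\square$\medskip}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}\ }
\numberwithin{equation}{section}

\begin{document}
\title{An Oxtoby--Ulam theorem for the reduction of symplectic homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
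\maketitle

\begin{abstract}
A symplectic homeomorphism that preserves a coisotropic submanifold acts on its reduction, and this action preserves the area when the reduction has dimension $2$. We prove that in large dimension it retains nothing of the volume. Given two non-atomic probability measures of full support on a closed connected symplectic manifold $X$ of large dimension, some Hamiltonian homeomorphism of $X\times T^*S^1$ preserves the hypersurface $X\times S^1$ and has a reduction that takes the first measure to the second.
\end{abstract}

\section{Introduction}

A homeomorphism is called symplectic (resp.\ Hamiltonian) when it is a $C^0$-limit of symplectic (resp.\ Hamiltonian) diffeomorphisms. By \cite{HLS1}, and \cite{Op1} for hypersurfaces, if such a map sends a coisotropic submanifold onto a smooth submanifold, the image is coisotropic and characteristic leaves go to characteristic leaves. The map thus induces a homeomorphism between local leaf spaces, called its reduction. These spaces are symplectic, and the problem is to decide how much of their geometry survives. The following results are on the side of rigidity:
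\begin{itemize}
\item A smooth reduction is symplectic \cite{BO,HLS2}.
\item For hypersurfaces, the reduction has the non-squeezing property \cite{BO}. In any codimension, it has it for small balls in the local model \cite{Op2}.
\item For split coisotropic subtori of $\mathbb T^{2n}$, it preserves spectral invariants \cite{HLS2}.
\item A reduction of dimension $2$ preserves the area \cite{Op2}.
\end{itemize}
Behind them lies the question, raised in \cite{HLS2}, of whether the reduction is itself a symplectic homeomorphism. The most elementary invariant of a symplectic homeomorphism is the Liouville measure, and these results do not reach it beyond dimension $2$.

\begin{question}
What remains of the Liouville measure in the reduction?
\end{question}

We answer this completely in large dimension. Call a measure \emph{good} if it is a Borel probability measure with no atom and with full support. Oxtoby and Ulam \cite{OU} proved that homeomorphisms act transitively on the good measures of a closed connected manifold. Reductions already do so.

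\begin{thm}\label{thm:main}
There is an integer $k_0$ with the following property. Let $X$ be a closed connected symplectic manifold of dimension $2k\geq 2k_0$, and $\mu,\mu'$ two good measures on $X$. Then there is a compactly supported Hamiltonian homeomorphism $h$ of $X\times T^*S^1$ whose restriction to the hypersurface $X\times S^1$ has the form $g\times\id$, with $g_*\mu=\mu'$.
\end{thm}

Here $g$ is the reduction of $h$. Taking for one of the two measures the normalized volume gives:

\begin{cor}
The reduction $g$ can be chosen with any one of the following properties.
\begin{itemize}
\item[(i)] It takes a set of full volume to a null set. Then its restriction to a non-empty open set is never a symplectic homeomorphism.
\item[(ii)] It takes a given closed set $A\neq X$ to a set of arbitrarily small volume.
\item[(iii)] It multiplies the volume by any prescribed positive density of mean $1$.
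\end{itemize}
\end{cor}

Property (ii) applies to an embedded ball, whose image still cannot be squeezed, by \cite{BO}. Products with the identity give the same statements in every codimension. The support of $h$ can be taken close to $X\times S^1$, so they also hold for the subtori of \cite{HLS2}. Finally, $h$ restricts to $g$ on the symplectic submanifolds $X\times\{(x,0)\}$. The answer to \cite[Question 4']{BO} is therefore negative in codimension $2$, the case in which \cite{BO} proves rigidity.

Theorem \ref{thm:main} is deduced from a single example.

\begin{thm}\label{thm:ex}
For $k\geq k_0$, there are a compactly supported Hamiltonian homeomorphism $h$ of $\C^k\times T^*S^1$, equal to $g\times \id$ on $\C^k\times S^1$, and a compact set $C_0\subset\C^k$ of positive volume such that $g(C_0)$ is a null set.
\end{thm}

\begin{remark}\rm
Opshtein asked whether reductions preserve capacities \cite[Question 3]{HLS2}. This $g$ does not preserve all of them. Let $c_B$ and $c^Z$ be the Gromov width and the cylindrical capacity. For $\lambda>0$, $c_\lambda=\max(c_B,\min(c^Z,\lambda\,\mathrm{vol}^{1/k}))$ is a normalized capacity, and the numbers $c_\lambda(U)$ determine the volume of $U$ when $c_B(U)<c^Z(U)$. Take for $U$ a bounded open set whose volume is changed by $g$, together with a thin neighbourhood of a huge sphere enclosing $U$ and the support of $g$. Then $c_B(U)$ stays bounded for reasons of volume. The shell is simply connected and contains a huge monotone Lagrangian torus, so $c^Z(U)$ is large \cite{Si2}.
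\end{remark}

The dimension enters at one point. Commutators supported in different factors of $\C^n$ multiply to a single commutator, whereas the Hofer cost of a commutator is a displacement energy, which does not grow with $n$. Iterating this gain through the scales, we pack very many copies of a thin set in a small volume (theorem \ref{thm:pack}). Our $k_0$ is not explicit. We do not know what happens for $2\leq k<k_0$, and we prove nothing about the non-squeezing and camel conjectures of \cite{Op2}.

The one substantial result that we quote is Edtmair's smooth version \cite{Ed1} of Banyaga's perfectness theorem \cite{Ba}. Several ideas are borrowed. These are Sikorav's trick \cite{Si1} and the double commutator of \cite{BIP}, one-sided comparison of Hamiltonians \cite{EP}, the use of perfectness to build embeddings \cite{Ed2}, Bing's shrinking \cite{Bi}, Katok's rearrangement of small cubes \cite{Ka}, and the back-and-forth argument behind Effros' theorem \cite{An}. That extra dimensions make embeddings flexible goes back to Guth \cite{Gu}.

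\paragraph{Organization of the paper:} Section \ref{sec:est} proves an estimate in Hofer's geometry, and section \ref{sec:pack} turns it into the packing theorem. We prove theorem \ref{thm:ex} in section \ref{sec:ex} and theorem \ref{thm:main} in section \ref{sec:main}.

\paragraph{Notation:}
\begin{itemize}
\item $\phi_H^t$ is the flow of $H$ and $\phi_H=\phi_H^1$. We write $\|f\|$ for the sup norm and $|A|$ for the measure of $A$.
\item $[u,v]=uvu^{-1}v^{-1}$. If $\sigma(\supp u)\cap\supp v=\emptyset$, then
\begin{equation}\label{eq:double}
[u,v]=[[u,\sigma],v]=(u\sigma u^{-1})\,\sigma^{-1}\,(v\sigma v^{-1})\,(vu\,\sigma^{-1}u^{-1}v^{-1}).
\end{equation}
\item The planes $\R^2(t,p)$ and $\R^2(x,y)$ are oriented so that $t$ and $x$ generate $\partial_p$ and $\partial_y$. We treat $T^*S^1$ as the plane $(x,y)$ with Hamiltonians that are $1$-periodic in $x$, and measure distances in this plane.
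\item Let $(\gamma_s)$ be an isotopy of $Z$ generated by $H_s$, with $\gamma_0=\id$, and $\chi$ a function on $Z'$. The time-one map of $\chi H_{s\chi}$ on $Z\times Z'$ is
\[
\gamma^\chi(z,z')=\big(\gamma_c(z),\ \phi_\chi^{H_c(\gamma_c(z))}(z')\big),\qquad c=\chi(z'),
\]
and $\gamma\mapsto\gamma^\chi$ is a group homomorphism. For $\chi=t$ we get the \emph{suspension} $(z,t,p)\mapsto(\gamma_t(z),t,p+H_t(\gamma_t(z)))$. The suspensions of a family $\gamma_{s,t}$ form an isotopy generated by the Hamiltonian of $s\mapsto\gamma_{s,t}$, which we call the $s$-Hamiltonian.
\item $Q=(0,1)^2$. The \emph{squares of level $j$} are the open squares of the grid $4^{-j}\Z^2$ in $Q$, and $Q_j$ is their union. The \emph{$l$-core} of $Q$ is $[4^{-l},1-4^{-l}]^2$, and similarly for any square.
\item For a union $E$ of squares of level $j$ and $f\in C_c^\infty(Q^r)$, $f_E$ is obtained by copying $f$ in each cube of $E^r$, without changing its values.
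\end{itemize}

\section{A one-sided estimate}\label{sec:est}

For $\phi,\psi\in\ham(Q^n)$, write $\phi\preceq_{a,b}\psi$ if $\psi^{-1}\phi=\phi_G$ for some time-dependent $G$ with $-a\leq G\leq b$. This relation is invariant under left and right multiplication, and the pairs $(a,b)$ add up in chains and in products. Moreover $\phi_H\preceq_{a,b}\phi_{H'}$ whenever $-a\leq H-H'\leq b$.

A \emph{bump} is a function $U\geq0$ in $C_c^\infty(Q)$ such that $\{U\geq c\}$ is a smooth closed disc for $0<c<\max U$.

\begin{prop}\label{prop:est}
There is $n_0$ such that the following holds for $n\geq n_0$. Given a bump $U$ and $f\in C_c^\infty(Q^{n-1})$ of mean zero, there is $C$ such that for every $j$ and every union $E$ of squares of level $j$,
\[
\phi_{U_E(z_1)f_E(z_2,\dots,z_n)}\preceq_{C,\,C4^{-j}}\id .
\]
\end{prop}

\subsection{Commutators of paths}

A \emph{path} in $W$ is a smooth family $(\gamma_s)_{s\in[0,1]}$ in $\ham(W)$ with $\gamma_0=\id$. Paths form a group. Fix a smooth $\xi:[0,1]\to[0,1]$ equal to $0$ on $[0,\frac12]$ and to $1$ near $1$. For autonomous $f$, let $\Gamma(f)$ be the path $\phi_f^{\xi(s)}$, so that $\Gamma(f)^\chi=\phi_{\xi(\chi)f}$.

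\begin{theorem}[{\cite[Corollary 1.6]{Ed1}}]\label{thm:ed}
Let $W$ be a connected open exact symplectic manifold and $W'\Subset W$ a connected open set. There are smooth maps $u_r,v_r$, $1\le r\le N$, from a neighbourhood of the identity in the kernel of the Calabi homomorphism of $\ham(W')$ to $\ham(W)$, such that $\phi=\prod_r[u_r(\phi),v_r(\phi)]$.
\end{theorem}

\begin{lemma}\label{le:perf}
Let $f\in C_c^\infty(W)$. If $f$ has mean zero, $\Gamma(f)$ is a product of commutators of paths. For any $f$ and any $\psi\in\ham(W)$, $\psi\Gamma(f)\psi^{-1}\Gamma(f)^{-1}$ is a commutator of paths.
\end{lemma}
\pf Writing $\phi_f^\tau$ as a high power of a map close to the identity, we get $\phi_f^\tau=\prod[a_r(\tau),b_r(\tau)]$ with entries smooth in $\tau\in[0,1]$. Multiply by the inverse of the same expression at $\tau=0$, which equals $\id$, and put $\tau=\xi(s)$. On $[0,\frac12]$, contract all entries to $\id$, using the same isotopy for the two occurrences of $a_r(0)$, and of $b_r(0)$. The product remains $\id$ there. For the second point, use a path equal to $\psi$ on $[\frac12,1]$.\cqfd

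Let $\Delta=\{I<4\}$ be the disc of area $4$, with action-angle coordinates $(I,\vartheta)$, $\vartheta\in\R/\Z$.

\begin{lemma}\label{le:kink}
Let $g$ be continuous, piecewise affine and compactly supported on $[0,4)$, with integral zero. There is $N$ such that $g$ is a uniform limit of smooth functions $g'$ for which $\Gamma(g'(I))$ is a product of $N$ commutators of paths in $\Delta$.
\end{lemma}
\pf A dyadic partition of unity gives $w\in C_c^\infty(0,\infty)$ with $\sum_{i\in\Z}2^{-i}w(2^iu)=u$ for $u>0$. Adding a term $v(u)-\frac12v(2u)$ does not change this sum, so we may assume $\int w=0$. For $i_0$ large, $g$ is then the sum of a smooth function of mean zero and of finitely many series
\[
c\sum_{i\geq i_0}2^{-i}w\big(2^i(I-I_0)\big),
\]
one for each corner $I_0>0$. Let $g'$ be obtained by truncating these series. All terms commute. The dilation $I\mapsto I_0+2^{-i}I$ conjugates the flow of $cw$ on a fixed annulus to the flow of the $i$-th term. By lemma \ref{le:perf}, each term thus gives a fixed number of commutators, supported in the dilated annulus. These annuli are disjoint when $i$ runs through a residue class modulo a fixed integer, and commutators with disjoint supports multiply to a single one.\cqfd

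A pair of smooth closed discs $D'\Subset D$ is \emph{$\eta$-thin} if the annulus $A=\overline{D\setminus D'}$ satisfies $|A|\leq\eta|D|$.

\begin{lemma}\label{le:wall}
There is an integer $N_1$ and, for each $\eps>0$, a number $\eta(\eps)>0$ with the following property. For each $\eta(\eps)$-thin pair in $Q$ with $|D|\leq\frac1{16}$, there are $\kappa,\kappa_+,\kappa_-,e\in C_c^\infty(Q)$, the first three bounded by $2$ and $\|e\|\leq\eps$, such that:
\begin{itemize}
\item[(i)] $\phi_\kappa(D)\cap D=\emptyset$;
\item[(ii)] $\pm\kappa\leq\kappa_\pm+\eps$ on $Q$, and $\max_A(\pm\kappa)\leq\min_A\kappa_\pm+\eps$;
\item[(iii)] $\Gamma(\kappa_+)\Gamma(\kappa_-)=\gamma\,\Gamma(e)$, where $\gamma$ is a product of $N_1$ commutators of paths.
\end{itemize}
\end{lemma}
\pf Rescale so that $|D|=\frac13$. Undoing this will only decrease the Hamiltonians. Now $|Q|>4$. Let $\Pi=\{1\leq I\leq2,\ 0\leq\vartheta\leq\frac13\}\subset\Delta$. If $\eta$ is small, Moser's argument embeds $\Delta$ symplectically in $Q$ so that $A$ lies in a prescribed neighbourhood of $\partial\Pi$, and $D$ near $\Pi$. We work in $\Delta$.

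Let $B_c=\{I\leq c\}$, and let $\kappa$ be a small smoothing, near $I=3$, of
\[
\tfrac12\max(3-I,0)=\tfrac12\int_0^3\mathbf 1_{B_c}\,dc .
\]
Its time-one map is a half-turn near $\Pi$, which gives (i). For $1<c<2$ put
\[
U_c^+=B_c\cup\Pi,\quad V_c^+=\Pi\setminus B_c,\quad U_c^-=B_c\setminus\Pi,\quad V_c^-=B_c\cap\Pi .
\]
For the other $c\in(0,3)$ put $U_c^\pm=B_c$ and $V_c^\pm=\emptyset$. These are four nested families of discs, and $\mathbf 1_{B_c}=\mathbf 1_{U_c^+}-\mathbf 1_{V_c^+}=\mathbf 1_{U_c^-}+\mathbf 1_{V_c^-}$.

Keep only the values $c\in\frac1N(\Z+\frac12)$, with $N$ large. Slightly enlarge the $U_c^+$ and slightly shrink the other discs, so that the boundaries are smooth, avoid $\partial\Pi$, and are pairwise disjoint among the discs carrying the same sign. Each family is taken to round concentric discs by an element of $\ham(\Delta)$. Smooth the indicator functions radially in these coordinates, in thin collars. Let $u^\pm$ and $v^\pm$ be $\frac1{2N}$ times the sums of the resulting functions over the families $U^\pm$ and $V^\pm$, and put
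\[
\kappa_+=u^+-v^+,\qquad \kappa_-=-u^--v^- .
\]
Up to errors that vanish as $N\to\infty$, we have $\kappa_\pm\geq\pm\kappa$ everywhere, while $\kappa_+=1$ and $\kappa_-=-\frac12$ near $\partial\Pi$. Since $\frac12\leq\kappa\leq1$ on $\partial\Pi$, (ii) holds for $N$ large and then $\eta$ small.

The functions $u^\pm$ and $v^\pm$ with the same sign commute. So $\Gamma(\kappa_+)\Gamma(\kappa_-)$ is a product of four conjugates of radial paths. By lemma \ref{le:perf} it equals four commutators times $\Gamma(\tilde g(I))$, where $\tilde g$ is the signed sum of the four radial functions. As $N\to\infty$, $\tilde g$ converges uniformly to
\[
g=g_{U^+}-g_{V^+}-g_{U^-}-g_{V^-},\qquad g_U(I)=\tfrac12\big|\{c\,:\,|U_c|>I\}\big| .
\]
The areas of the discs are piecewise affine in $c$ with non-zero slopes, so $g$ is continuous and piecewise affine. Its integral vanishes because $|U_c^+|-|V_c^+|=|U_c^-|+|V_c^-|$. Lemma \ref{le:kink} gives (iii), with $e=\tilde g-g'$.\cqfd

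\subsection{Proof of proposition \ref{prop:est}}

A \emph{commutator of level $j$} is $[u,v]$ with $u,v\in\ham(Q_j^n)$. It is \emph{$\eta$-sharp in direction $i$} if each square of level $j$ contains an $\eta$-thin pair such that $u$ and $v$ are supported in $\{z_i\in\bigcup D\}$, and $u^{\pm1},v^{\pm1}$ do not change $z_i$ on $\{z_i\in\bigcup D'\}$. Every word in $u,v$ then preserves $z_i$ outside the annuli, and preserves each set $\{z_i\in A\}$.

Put $N_2=32N_1$. The point of the next lemma is that $N_2$ depends neither on $n$ nor on $r$.

\begin{lemma}\label{le:trade}
Let $j\geq1$ and $\eps\le1$. Let $\phi_1,\dots,\phi_r$ be commutators of level $j$ that are $\eta(\eps)$-sharp in distinct directions $i_1,\dots,i_r$. For every $\eta'>0$ there is a product $\psi$ of $N_2$ commutators of level $j-1$, all $\eta'$-sharp in the other $n-r$ directions, such that
\[
\phi_1\cdots\phi_r\preceq_{C16^{-j},\,C\eps}\psi .
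\]
Moreover $\phi_1\preceq_{C16^{-j},\,C16^{-j}}\id$. Here $C$ depends only on $n$.
\end{lemma}
\pf Consider one of the commutators, with direction $i$. Split it into $16$ commutators with disjoint supports, according to the position of the square of level $j$ containing $z_i$ inside its square of level $j-1$. Let $[u,v]$ be one of these. It comes with one thin pair in each square of level $j-1$. Applying lemma \ref{le:wall} in all these squares gives functions $\kappa,\kappa_\pm,e$ and a path $\gamma$ in $Q_{j-1}$, with $\|\kappa\|,\|\kappa_\pm\|\leq C16^{-j}$.

Do this for all $16r$ commutators. Then choose an $\eta'$-thin pair in each square of level $j-1$, and a function $\rho:Q\to[0,1]$ supported in the outer discs and equal to $1$ on the inner ones. Take the inner discs so large that their interiors contain the supports of all the functions and paths just produced, and all projections of the supports of the maps $u,v$. For a path $\gamma$ acting on the factor $z_i$, put
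\[
\Lambda_i(\gamma)=\gamma^{\chi_i},\qquad\chi_i=\prod_{l\neq i}\rho(z_l).
\]

Identity \eqref{eq:double} applies to $\sigma=\Lambda_i(\Gamma(\kappa))$. It writes $[u,v]$ as a product of four conjugates of $\sigma^{\pm1}$, which proves the last assertion. These conjugates are generated by $\pm(\xi(\chi_i)\kappa)\circ w^{-1}$, where $w$ is a word in $u,v$. We have $\chi_i=1$ on the support of $w$, and $w$ changes $z_i$ only within an annulus. By (ii), these functions are at most $\xi(\chi_i)\kappa_\pm+\eps$. Hence
\[
[u,v]\preceq\Lambda_i\big(\Gamma(\kappa_+)\Gamma(\kappa_-)\big)^2\preceq\Lambda_i(\gamma)^2,
\]
both times with constants $(C16^{-j},C\eps)$. Therefore $\phi_a\preceq\Lambda_{i_a}(\gamma_a)$ with such constants, where $\gamma_a=\prod_{b=1}^{N_2}[\alpha_{ab},\beta_{ab}]$.

The Hamiltonian of $\Lambda_i(\gamma)$ depends on $z_l$, $l\neq i$, only through $\rho(z_l)$, and $\rho$ is constant on the supports of our paths. So for $i\neq i'$ the Hamiltonians of $\Lambda_i(\gamma)$ and $\Lambda_{i'}(\gamma')$ Poisson-commute at all pairs of times. Thus
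\[
\psi:=\prod_a\Lambda_{i_a}(\gamma_a)=\prod_{b=1}^{N_2}\Big[\prod_a\Lambda_{i_a}(\alpha_{ab}),\ \prod_a\Lambda_{i_a}(\beta_{ab})\Big].
\]
The same form of the Hamiltonians shows that these commutators are $\eta'$-sharp in the remaining directions.\cqfd

We now prove the proposition, with $m=256N_2$ and $n_0=2m$. The case $j\leq3$ is trivial. Let $N=16^j$ and $c=\max U$, and fix $\eps$ very small in terms of $j$. All commutators below are taken $\eta(\eps)$-sharp.

For $1\leq r<N$, choose a thin pair with outer disc $\{U\geq cr/N\}$, the annuli being disjoint. Let $\rho_r$ be a cut-off supported in the outer disc and equal to $1$ on the inner one. Replacing $U$ by $\frac cN\sum_r\xi(\rho_r)$ changes the Hamiltonian by at most $C16^{-j}$. The new Hamiltonian is a sum of commuting terms, whose time-one maps are $\Gamma(cf_E/N)^{(\rho_r)_E}$. In each cube, $\Gamma(cf_E/N)$ is a rescaled copy of the fixed path $\Gamma(cf)$. By lemma \ref{le:perf}, we get a product of at most $C16^j$ commutators of level $j$, sharp in direction $1$.

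Apply lemma \ref{le:trade} to each of them separately. This gives at most $C16^j$ commutators of level $j-1$, each sharp in at least $m$ directions. Group them in consecutive blocks of at most $m$, choose distinct directions within each block, and apply the lemma to the blocks. The new commutators are sharp in at least $n-m\geq m$ directions, so we can repeat. After $i$ such rounds we are at level $j-1-i$, and the number of commutators is
\[
M_i\leq C\,16^j\,256^{-i}+2N_2 .
\]
Stop at $i=\lfloor j/2\rfloor$ and use the last assertion of the lemma. This costs $CM_i16^{i-j}\leq C4^{-j}$ on both sides. The earlier rounds contribute at most $C\sum_iM_i16^{i-j}\leq C$ to the first constant, and at most $4^{-j}$ to the second if $\eps$ is small enough.\cqfd

\section{A packing theorem}\label{sec:pack}

For each $l\geq2$, fix $\varphi_l\in C_c^\infty(Q)$ with values in $[0,1]$, equal to $1$ near the $l$-core. Given $j$ and $i\geq j+l$, let $E(i)$ be the union of the squares of level $i$ contained in the $l$-core of a square of level $j$. Let $S(l,j,j')$ be the compact set of $z\in Q^n$ such that all coordinates of $z$ lie in $\supp(\varphi_l)_{Q_j}$, and at least one lies outside the interiors of the $l$-cores of the squares of $E(j')$. It is what remains of the cubes of level $j$ after many tiny cubes have been dug out.

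\begin{theorem}\label{thm:pack}
Let $n\geq n_0$ and $\eps>0$. For every large enough $l$, there are integers $j,R,L$ with $L\leq\eps R$ and the following property. Let $j'\geq j+l$, $S=S(l,j,j')$, and let $D$ be a compact subset of one of the $L$ open unit squares of $(0,1)\times(0,L)$. Then there are
\[
\Theta_1=\id,\ \Theta_2,\dots,\Theta_R\in\ham\big(Q^n\times(0,1)\times(0,L)\big)
\]
such that the sets $\Theta_r(S\times D)$ are pairwise disjoint.
\end{theorem}

It is essential that $R$ and $L$ do not depend on $j'$. In this section, the last factor has coordinates $(t,p)$.

\begin{lemma}\label{le:comb}
Let $H,H'\in C_c^\infty(Q^n)$ be bounded by $C$, with $\phi_H\preceq_{C,\eps}\phi_{H'}$ and $0<\eps\leq C$. There is a Hamiltonian isotopy of $Q^n\times[0,1]\times\R$, tangent to the boundary and supported in $\{|p|\leq6C\}$, whose end takes $\{p\leq H\}$ into $\{p\leq H'+2\eps\}$.
\end{lemma}
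\pf Write $\phi_H=\phi_{H'}\phi_G$ with $-C\leq G\leq\eps$. The loop $\lambda_t=\phi_{H'}^t\phi_G^t\phi_H^{-t}$ has Hamiltonian bounded by $3C$. Its suspension takes $\{p\leq H\}$ onto $\{p\leq H'+G_t\circ\phi_{H'}^{-t}\}$. Let $\lambda^{(s)}$ be its conjugate by the homothety of ratio $s\leq1$ about the centre of $Q^n$, whose Hamiltonian is bounded by $3Cs^2$.

The suspensions of $(\lambda^{(s_0)})^{-1}\lambda^{(s)}$, $s_0\leq s\leq1$, form an isotopy that starts at the identity. For $s_0$ small it changes $p$ by at most $4C$, and its end has the required property. Its Hamiltonian vanishes for $t=0,1$. Multiply it by a function of $p$ equal to $1$ on $[-5C,5C]$ and supported in $[-6C,6C]$. This does not affect the motion of the hypersurface $\{p=H\}$.\cqfd

\noindent{\it Proof of theorem \ref{thm:pack}:} Choose bumps $U,\beta\leq1$, with $U=1$ on $\supp\varphi_l$, and $\beta$ supported inside the $l$-core with $\int\beta\geq1-5\cdot4^{-l}$. Define $c\geq1$ by $\int U=c\,|l\text{-core}|\int\beta$, and write $c^n=1+\delta$. Then $\delta\to0$ as $l\to\infty$. Constants now depend on $n$ and $l$, but not on $j,j'$. Put
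\[
B=\prod_aU_{Q_j}(z_a),\qquad B_i=\prod_a\beta_{E(i)}(z_a).
\]
Then $B_{j'}\leq B$, and on $S$ we have $B=1$ and $B_{j'}=0$.

Consider the sequence $B,\ c^nB_{j+l},\ c^nB_{j+l+1},\dots,c^nB_{j'}$. Two consecutive terms have the form $H=\prod V_E(z_a)$ and $H'=\prod V'_E(z_a)$, where $E$ is a union of squares of some level $i$. The levels are $j,j+l,\dots,j'-1$. Only two pairs $(V,V')$ occur. In each, $V$ and $V'$ have the same integral and are finite sums of bumps with disjoint supports. We claim that
\[
\phi_H\preceq_{C,\,C4^{-i}}\phi_{H'} .
\]
Change $V$ into $V'$ first in the variables $z_2,\dots,z_n$, then in $z_1$. Each time, up to permuting the variables, we compare $W_E(z_1)P_E$ with $W_E(z_1)P'_E$, where $W\in\{V,V'\}$ and $P,P'\in C_c^\infty(Q^{n-1})$ have the same integral. Choose $P''$ with this integral and with support disjoint from those of $P$ and $P'$. Proposition \ref{prop:est}, applied to each bump of $W$ with $f=P-P''$ and with $f=P''-P'$, proves the claim.

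Apply lemma \ref{le:comb} to each step, translated in $p$ by the error accumulated so far. We obtain an isotopy supported in $\{|p|<C\}$, whose end $\Xi$ satisfies
\[
\Xi\{p\leq B\}\subset\{p\leq B_{j'}+\eps'\},\qquad\eps'=\delta+C4^{-j}.
\]
Take $l$, and then $j$, so large that $\eps'\leq\eps/2$. Let $\Xi_r$ be the conjugate of $\Xi$ by the translation of $p$ by $r\eps'$. Let $X_r$ be the translate of $S\times D$ obtained by moving the unit square of $D$ to $(0,1)\times(r\eps',r\eps'+1)$. It lies in $\{p\leq B+r\eps'\}$ and misses $\{p\leq B_{j'}+r\eps'\}$. For $r<r'$, the set $\Xi_{r'-1}\cdots\Xi_r(X_r)$ lies in $\{p\leq B_{j'}+r'\eps'\}$, so it misses $X_{r'}$. Hence the sets
\[
\Xi_R\cdots\Xi_r(X_r),\qquad1\leq r\leq R,
\]
are pairwise disjoint.

They are reached from $X_1$ by Hamiltonian isotopies whose traces stay in $Q^n\times(0,1)\times(-C,C+R\eps'+1)$. For $R$ large, the last interval fits in one of integer length $L\leq\eps R$. Translate it to $(0,L)$, cut off the isotopies near their traces, and compose all the resulting maps with the inverse of the first.\cqfd

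\section{Proof of theorem \ref{thm:ex}}\label{sec:ex}

We first build a limit of Hamiltonian diffeomorphisms that collapses a family of segments of the hypersurface, whose union has positive volume in the reduction. We then shrink these segments.

\subsection{Returns}

A \emph{return} of $f\in C_c^\infty(V)$ in $V$, with constants $(c_1,c_2,c_3)$, is a smooth family $\gamma_{s,\tau}\in\ham(V)$, $s\geq0$, $\tau\in[0,1]$, such that
\[
\gamma_{s,0}=\gamma_{0,\tau}=\id,\qquad\gamma_{s,1}=\phi_f^s,
\]
whose $\tau$-Hamiltonian is bounded by $c_1s+c_2$ and whose $s$-Hamiltonian is bounded by $c_3$. Returns of commuting functions can be multiplied. The constants then add up, and do not increase if the sets $V$ are disjoint. The \emph{trivial return} $\phi_f^{s\tau}$ has constants $(\|f\|,0,\|f\|)$.

\begin{lemma}\label{le:sik}
Let $\|f\|\leq1$. Let $\Theta_1=\id,\dots,\Theta_R\in\ham(V)$ be such that the $\Theta_r(\supp f)$ are disjoint. Let $\kappa\in C_c^\infty(V)$ be such that $\phi_\kappa(\supp f)$ misses the supports of all the $\Theta_r$. Then $f$ has a return in $V$ with constants $(1/R,4R\|\kappa\|,5)$.
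\end{lemma}
\pf Let $\bar f=\frac1R\sum f\circ\Theta_r^{-1}$, so that $\|\bar f\|\leq1/R$, and put
\[
\gamma_{s,\tau}=\phi_{\bar f}^{s\tau}\prod_r\big[[\phi_f^{s/R},\phi_\kappa^\tau],\Theta_r\big].
\]
For $\tau=1$, \eqref{eq:double} shows that the $r$-th factor is the time $s/R$ of the flow of $f-f\circ\Theta_r^{-1}$. So $\gamma_{s,1}=\phi_f^s$. Each double commutator contains four letters depending on $s$ and four depending on $\tau$, which gives the bounds.\cqfd

\begin{lemma}\label{le:layer}
There is a bounded neighbourhood $V$ of $Q^d$ in $\C^d$ with the following property. Let $F\in C_c^\infty(Q^d)$ and $\rho\in C_c^\infty(0,\delta)$ take values in $[0,1]$, and let $R\geq1$. For $\ell$ large, $F(z)\rho(y)$ has a return in $V\times\R/\ell\Z\times(0,2R\delta)$ with $c_1=1/R$.
\end{lemma}
\pf Let $B\in C_c^\infty(Q^d)$ equal $1$ near $\supp F$. Let $\sigma_\tau$ be a fixed compactly supported Hamiltonian isotopy of $\C^d$ that displaces $Q^d$, and $B'=B\circ\sigma_1^{-1}$. Since $[\phi_B^s,\sigma_1]=\phi_{B-B'}^s$, the formula
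\[
\lambda^b_x=\big[\phi_B^{b\ell},\sigma_{\xi(x/\ell)}\big]^{-1}\phi_{B-B'}^{bx},\qquad0\leq x\leq\ell,
\]
defines smooth $\ell$-periodic loops, with $\lambda^0=\id$. Their suspensions in the plane $(x,y)$ form a Hamiltonian isotopy parametrized by $b\geq0$. On $\{z\in\supp F\}$ it changes $y$ by $b+O(1/\ell)$, uniformly in $b$. For $\ell$ large, the images of $\supp(F\rho)$ at $b=0,2\delta,\dots,2(R-1)\delta$ are thus disjoint, and the trace up to the last of these times stays in $\{0<y<2R\delta\}$. Cutting off in $y$ gives maps $\Theta_r$. Apply lemma \ref{le:sik}, with a Hamiltonian that moves $Q^d$ off the support of $\sigma$, cut off in $y$.\cqfd

\subsection{The elementary step}

For a function $G(z,t)\geq0$ on $Z\times\R$, define on $Z\times\R^2$
\[
P_G=p-\min\big(\max(p,0),G\big),\qquad\pi_G(z,t,p)=(z,t,P_G).
\]
The map $\pi_G$ collapses each segment $\{0\leq p\leq G\}$ and lowers what lies above it.

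Let $f\geq0$ have a return $\gamma$ in $V\subset Z$. Let $J$ be a final subinterval of $(0,W)$. Let $a(t)\geq0$ be compactly supported in $(0,W)\setminus\bar J$, and put $u(t)=\int_0^ta$ and $T=u(W)$. Assume that
\begin{equation}\label{eq:cond}
2(c_1T+c_2)\leq\eps|J| .
\end{equation}
Let $\tau(t)$ go from $0$ to $1$ inside $J$, with slope at most $2/|J|$, and consider the loops
\[
\lambda_{s,t}=\gamma_{sT,\tau(t)}\,\phi_f^{-su(t)},\qquad0\leq s\leq1 .
\]
Their $t$-Hamiltonian is $-saf$ outside $J$, and is bounded by $\eps$ on $J$. Their $s$-Hamiltonian $K$ satisfies $\|K\|\leq T(c_3+\|f\|)$. Let $\Omega_s$ be the flow of $\zeta(p)K$, where the cut-off $\zeta$ equals $1$ for $p\geq-2\eps$ and $0$ for $p\leq-3\eps$. It is supported in $V\times(0,W)\times[-3\eps,\infty)$. We say that $\Omega_s$ \emph{removes} $saf$.

\begin{lemma}\label{le:step}
\begin{itemize}
\item[(i)] On $\{p\geq saf-\eps\}$, $\Omega_s$ is the suspension of $\lambda_{s,\cdot}$.
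\item[(ii)] For $p\geq-\eps$ and $t\in(0,W)\setminus J$, $\Omega_s^{-1}(z,t,p)=(\phi_f^{su(t)}(z),t,p+saf)$.
\item[(iii)] If $G\geq0$ vanishes for $t\in J$ and is invariant under the flow of $f$, then
\[
\|P_G\circ\Omega_s-P_{G+saf}\|\leq4\eps .
\]
\end{itemize}
\end{lemma}
\pf Under the suspensions, a point as in (i) stays in $\{p\geq-2\eps\}$ up to time $s$. This gives (i), hence (ii). On $\{p\geq saf\}$, the two functions in (iii) agree for $t\notin J$ and differ by at most $\eps$ for $t\in J$. They also agree on $\{p\leq-3\eps\}$. The image of $\{p\geq saf\}$ contains $\{p\geq\eps\}$, so the remaining set $\{-3\eps<p<saf\}$ is sent into $\{-3\eps<p<\eps\}$. On this set, both functions take values in $[-3\eps,\eps]$.\cqfd

\subsection{A collapsing map}

Put $k_0=n_0+2$, $n=k-2$ and $d=n+1$. We use coordinates $(z,t,p,x,y)$ on $\C^d\times\R^2\times\R^2=\C^k\times\R^2$. From now on, $C$ depends only on $k$.

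\step{Step 1: the data.} We choose sequences indexed by $\nu\geq0$, in the following order.
\begin{itemize}
\item $\eps_\nu=10^{-\nu}\eps_0$, with $\eps_0$ small in terms of $k$. Also $\eta_0=\frac1{10}$ and $\eta_{\nu+1}=\eps_\nu\eta_\nu/8$.
\item A strictly increasing sequence $l_\nu\geq2$, and $j_\nu,R_\nu,L_\nu$ given by theorem \ref{thm:pack} for $\eps=\eps_\nu\eta_\nu/4$.
\item $\delta_\nu>0$ with $5R_\nu\delta_\nu\leq\min(\eps_\nu,\delta_{\nu-1}/2)$. Then $\chi_\nu(y)\in[0,1]$, supported in $(-\delta_\nu,\delta_\nu)$ and equal to $1$ on $[-\delta_\nu/2,\delta_\nu/2]$.
\item Large powers of $4$, $\ell_\nu$ and then $W_\nu$, specified in step 2.
\item Finally, by induction, very large integers $m_\nu$, with $m_{\nu+1}\geq m_\nu+j_\nu+l_\nu$.
\end{itemize}
Put $r_\nu=4^{-m_\nu}$. The \emph{model of stage $\nu$} is related to our space by the conformally symplectic map
\[
(z,t,p,x,y)\mapsto(r_\nu z,\ r_\nu^2t,\ p,\ r_\nu^2x,\ y).
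\]

Let $E_0=Q_{m_0+j_0}$. Let $E_{\nu+1}$ be the union of the squares of level $m_{\nu+1}+j_{\nu+1}$ contained in the $l_\nu$-cores of the squares of $E_\nu$. Put $\varphi^\nu=(\varphi_{l_\nu})_{E_\nu}$ and $F_\nu(z)=\prod_{i=1}^d\varphi^\nu(z_i)$. In the model, $F_\nu$ consists of copies of one fixed function, placed in some of the unit cubes.

The \emph{intervals of stage $\nu$} have length $w_\nu=r_\nu^2W_\nu$. In each of them, $J$ is the final part of length $\eta_\nu w_\nu$. The function $a_\nu(t)\in[0,1]$ is compactly supported in the rest, and equals $1$ on a subinterval of length $(1-\eta_\nu-\eta_{\nu+1})w_\nu$. Its shape in the model is fixed. Stage $0$ has the single interval $(0,w_0)$. The intervals of stage $\nu+1$ are the open intervals of the grid $w_{\nu+1}\Z$ contained in $\{a_\nu=1\}$. For $m_{\nu+1}$ large, the integral of $a_\nu-a_{\nu+1}$ over an interval of stage $\nu$ is at most $4\eta_{\nu+1}w_\nu$.

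Put
\[
G_\nu=a_\nu(t)F_\nu(z)\chi_\nu(y),\qquad\pi_\nu=\pi_{G_\nu},\qquad\cP_\nu=\{G_\nu=1,\ p\geq-\eps_\nu\}.
\]
The sets $\cP_\nu$ decrease to $\mathcal S=\mathcal K\times[0,\infty)\times\R\times\{0\}$, where $\mathcal K=\bigcap\{a_\nu F_\nu=1\}$. This compact set has positive measure, because $\sum4^{-l_\nu}$ and $\sum\eta_\nu$ converge.

\step{Step 2: passing from $G_\nu$ to $G_{\nu+1}$.} Write
\[
G_\nu-G_{\nu+1}=a_\nu F_\nu(\chi_\nu-\chi_{\nu+1})+a_\nu(F_\nu-F_{\nu+1})\chi_{\nu+1}+(a_\nu-a_{\nu+1})F_{\nu+1}\chi_{\nu+1}.
\]
We remove these terms piece by piece, in all intervals of stage $\nu$ at once. We work in the model, with $\eps=\eps_\nu$ and $W=W_\nu$. All pieces are non-negative and vanish for $t\in J$. As functions of $(z,x,y)$, they commute with each other and with $G_\nu,G_{\nu+1}$.

\emph{First term.} Split $\chi_\nu-\chi_{\nu+1}$ into its parts $\rho$ in $\{y>0\}$ and in $\{y<0\}$. In one unit cube, lemma \ref{le:layer} and its image under $(x,y)\mapsto(-x,-y)$ give returns of $F_\nu\rho$, periodic of period $\ell_\nu$ and supported in $\{0<|y|<2R_\nu\delta_\nu\}$. Since $1/R_\nu\leq\eps_\nu\eta_\nu/4$, \eqref{eq:cond} holds for $W_\nu$ large. We use the map $\Omega_1$ of the elementary step, with $Z=\C^d\times\R/\ell_\nu\Z\times\R$. Colour the unit cubes with $C$ colours so that the translates of $V$ of one colour are disjoint, and treat one colour at a time.

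These maps of the model do not depend on $m_\nu$. Their Hamiltonians have bounded derivatives, so they move $x$ by a bounded amount. In the original coordinates and for $m_\nu$ large, they are thus $1$-periodic in $x$ and move $z,t,x,y$ by at most $\eps_\nu$.

\emph{Second term.} We have $F_\nu-F_{\nu+1}=\sum_if_i$, where
\[
f_i=\prod_{e<i}\varphi^{\nu+1}(z_e)\cdot(\varphi^\nu-\varphi^{\nu+1})(z_i)\cdot\prod_{e>i}\varphi^\nu(z_e).
\]
Regard a factor other than $z_i$ as the last one. In each unit cube of the model, $f_i$ is then supported in a set $S(l_\nu,j_\nu,j')\times D$. Group the unit cubes in columns of $L_\nu$ cubes along the last factor. Theorem \ref{thm:pack} and lemma \ref{le:sik} apply to each cube of a column, with $\kappa$ generating a cut-off translation that displaces the column. So the restriction of $f_i$ to a column has a return in the $2$-neighbourhood of this column, with constants
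\[
(L_\nu/R_\nu,\ c_2,\ 5L_\nu),
\]
where $c_2$ depends only on $k,L_\nu,R_\nu$. These constants \emph{do not depend on $m_{\nu+1}$}, and \eqref{eq:cond} holds for $W_\nu$ large.

Colour the columns with $C$ colours so that these neighbourhoods are disjoint within one colour. For each $i$ and each colour we get an isotopy $\Omega=(\Omega_s)$ of $\C^k$, with $Z=\C^d$, and we use the map $\Omega^{\chi_{\nu+1}(y)}$. It preserves $y$ and acts as $\Omega_{\chi_{\nu+1}(y)}$ on $\C^k$. In the original coordinates, it moves $z$ by at most $CL_\nu r_\nu$, $t$ by at most $w_\nu$, and $x$ by at most $\|\chi_{\nu+1}'\|(5L_\nu+1)w_\nu$. All three are less than $\eps_\nu$ for $m_\nu$ large.

\emph{Third term.} Proceed as for the second, with $a=a_\nu-a_{\nu+1}$ and the trivial return of $F_{\nu+1}$. Condition \eqref{eq:cond} reads $8\eta_{\nu+1}\leq\eps_\nu\eta_\nu$.

\medskip
Let $\Psi_\nu$ be the composition of these maps. There are at most $C$ of them, so lemma \ref{le:step}(iii) gives the first of the inequalities
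\begin{equation}\label{eq:close}
d_{C^0}(\pi_{\nu+1}\circ\Psi_\nu,\pi_\nu)\leq C\eps_\nu,\qquad d_{C^0}(\Psi'_\nu,\pi_\nu)\leq C\eps_\nu .
\end{equation}
The Hamiltonian diffeomorphism $\Psi'_\nu$ in the second is obtained by removing all of $G_\nu$ in the same way as the first term. For this we apply lemma \ref{le:layer}, translated in $y$, to $\rho=\chi_\nu$, and take $\ell_\nu,W_\nu,m_\nu$ large enough for this return as well. The following properties hold.
\begin{itemize}
\item[(a)] $\Psi_\nu$ preserves $\{y=0\}$, and acts there as a symplectomorphism of $\C^k$ times the identity in $x$. Indeed, the maps for the first term are supported off $\{y=0\}$, and $\chi_{\nu+1}=1$ near $0$.
\item[(b)] $\Psi_{\nu+1}$ and $\pi_{\nu+1}$ are the identity outside $\cP_\nu$, if $m_{\nu+1}$ is large. This uses that $\varphi_{l_\nu}=1$ \emph{near} the core.
\item[(c)] $\Psi_\nu^{-1}(\cP_\nu)\subset\cP_\nu$, and $\Psi_\nu=\id$ on $\cP_{\nu+1}$. This follows from lemma \ref{le:step}(ii). The flows involved preserve $G_\nu$. On $\cP_{\nu+1}$, each piece vanishes and its factor depending on $(z,y)$ is critical.
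\end{itemize}

\step{Step 3: the limit.} Let $\Phi_\nu=\Psi_{\nu-1}\cdots\Psi_0$. By \eqref{eq:close}, $\pi_\nu\Phi_\nu$ converges uniformly to a map $\mathsf c$, which is also the uniform limit of the Hamiltonian diffeomorphisms $\Psi_\nu'\Phi_\nu$. By (a), on $\{y=0\}$ it is the product of a map of $\C^k$ with the identity in $x$.

By (c), $\Phi_\nu=\id$ on $\cP_\nu$. So on $\mathcal S$, $\mathsf c$ replaces $p$ by $\max(p-1,0)$ and fixes the other coordinates. If a point $q$ is not in $\cP_\nu$, then $\Phi_{\nu+1}(q)\notin\cP_\nu$, again by (c). By (b), $\mathsf c(q)=\Phi_{\nu'}(q)\notin\mathcal S$ for all $\nu'>\nu$. Hence $\mathsf c$ is injective off $\mathcal S$, and its only non-trivial fibres are the segments
\[
\{(z,t)\}\times[0,1]\times\{(x,0)\},\qquad(z,t)\in\mathcal K .
\]

Fix a large compact box $\mathcal B$ in the variables $(z,t,y)$. Call a map \emph{tubular} if it is the identity outside $\{(z,t,y)\in\mathcal B,\ p\geq-1\}$, and if on $\{p\geq5\}$ it commutes with upward translations of $p$ and changes $p$ by at most $2$. By lemma \ref{le:step}(i) and (iii), and since $\eps_0$ is small, the maps $\Psi'_\nu\Phi_\nu$ and the isotopies that define them are tubular. So is $\mathsf c$.

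\subsection{Shrinking the segments}

Let $\mathcal A$ be the group of time-one maps of Hamiltonians supported in $\{(z,t,y)\in\mathcal B,\ -1\leq p\leq2\}$ that satisfy (a).

\begin{lemma}\label{le:shrink}
For every $\eps>0$, there is $\alpha\in\mathcal A$ such that $d_{C^0}(\mathsf c\alpha,\mathsf c)<\eps$ and all fibres of $\mathsf c\alpha$ have diameter less than $\eps$.
\end{lemma}
\pf On the square $(-1,1)^2$, consider the area enclosed by the level curves of $(1-u^2)(1-v^2)$. The flow of this function has period $1$, and commutes with the rotation by a right angle, which preserves each orbit. So a quarter of this function generates a rotation by a right angle. We can cut it off arbitrarily near the boundary.

Fix $\nu$ large, then $\nu'\gg\nu$. Transport this construction affinely to the rectangles $I\times(-\eps_\nu,1+\eps_\nu)$, where $I$ runs through the intervals of stage $\nu'$. We get $\kappa(t,p)$ with $\|\kappa\|\leq w_{\nu'}$, such that $\phi_\kappa^{-1}$ makes horizontal every segment $\{t\}\times[0,1]$ with $a_{\nu'}(t)=1$. Let $\alpha$ be the time-one map of $F_{\nu+1}(z)\chi_{\nu+1}(y)\kappa(t,p)$.

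Then $\alpha^{-1}$ takes the non-trivial fibres of $\mathsf c$ to segments of length at most $w_{\nu'}$. Moreover $\alpha$ fixes $y$, and moves $z,t,x$ by at most $\eps_\nu$. It is supported in $\cP_\nu\cap\{p\leq1+\eps_\nu\}$, where $\pi_\nu\Phi_\nu=\pi_\nu$ and $|P_{G_\nu}|\leq\eps_\nu$. By \eqref{eq:close}, $d_{C^0}(\mathsf c\alpha,\mathsf c)\leq C\eps_\nu$.\cqfd

Let $\mathcal E$ be the uniform closure of $\mathsf c\mathcal A$. Its elements are tubular, and equal $\mathsf c$ outside a set that is compact modulo $x\mapsto x+1$. So those whose fibres all have diameter less than $\eps$ form an open subset of $\mathcal E$. This subset is dense: to approximate $\mathsf c\alpha_0$, use $\mathsf c\alpha\alpha_0$ with $\alpha$ as in the lemma. By Baire's theorem, $\mathcal E$ contains an injective map $h_0$. It is proper, hence a homeomorphism by invariance of domain, and likewise it equals $g_0\times\id$ on $\{y=0\}$ for a homeomorphism $g_0$ of $\C^k$.

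Write $h_0=\lim\mathsf c\alpha_i$. Each $\alpha_i$ preserves the volume of $\C^k$, and $\mathsf c$ takes $\mathcal K\times[0,1]$ to $\mathcal K\times\{0\}$. So the preimage under $g_0$ of any closed neighbourhood of $\mathcal K\times\{0\}$ has volume at least $|\mathcal K|$. Therefore the compact set $C_0=g_0^{-1}(\mathcal K\times\{0\})$ has positive volume, and its image is a null set. It lies in $\{p<5\}$.

It remains to make the support compact. Let $\mathsf t$ be the translation of $p$ by $10$. For a tubular homeomorphism $\psi$, $[\psi,\mathsf t]$ is supported in $\{(z,t,y)\in\mathcal B,\ -1\leq p\leq20\}$ and equals $\psi$ on $\{p\leq9\}$. Now $h_0$ is a uniform limit of ends $\psi_i$ of tubular Hamiltonian isotopies, whose Hamiltonians do not depend on $p$ for $p$ large. Hence $h=[h_0,\mathsf t]$ is the uniform limit of the maps $[\psi_i,\mathsf t]$, which are generated by Hamiltonians supported in a fixed compact subset of $\C^k\times T^*S^1$. It satisfies theorem \ref{thm:ex}.\cqfd

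\section{Proof of theorem \ref{thm:main}}\label{sec:main}

Let $\cG$ be the group of homeomorphisms $h$ of $X\times\R^2$ that have the form $g\times\id$ on $\{y=0\}$, and that are uniform limits of time-one maps of Hamiltonians $1$-periodic in $x$ and supported in $\{|y|\leq1\}$. It is complete for the distance $d_{C^0}(h,h')+d_{C^0}(h^{-1},h'^{-1})$. It acts continuously on probability measures on $X$, with their weak topology, by $h\mu=g_*\mu$.

For an open Darboux cube $V\subset X$, let $\cG(V,\eps)$ be the set of $h\in\cG$ that are supported in $V\times\{|y|<\eps\}$ and move $x$ by less than $\eps$.

\begin{lemma}\label{le:local}
Let $\mu,\mu'$ be non-atomic probability measures that agree outside $V$. For every $\eps>0$, $\mu'$ lies in the closure of $\cG(V,\eps)\mu$.
\end{lemma}
\pf \emph{We first make $\mu$ almost singular.} Let $\sigma$ be the mass in $V$ of its absolutely continuous part, and assume $\sigma>0$. Take a cube of $\C^k$ over which the map of theorem \ref{thm:ex} and its approximations are supported, and let $v>0$ be the proportion of this cube occupied by $C_0$. Choose a compact null set $N\subset V$ that carries all but $v\sigma/4$ of the singular mass of $V$.

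Rescale the map of theorem \ref{thm:ex} by $1/i$ in all coordinates, where $i$ is a large integer. Place a copy of it in each cube of the corresponding grid contained in $V\setminus N$. The product $h$ of these copies lies in $\cG(V,\eps')$, for any given $\eps'$, if $i$ is large. The copies of $C_0$ carry an absolutely continuous mass that tends to $v\sigma$, and they are sent to a null set, while $N$ is fixed. So the absolutely continuous mass of $h\mu$ in $V$ is at most $(1-v/2)\sigma$. Iterating with summable $\eps'$, we may assume that all but an arbitrarily small part of $\mu_{|V}$ is carried by a compact null set $N\subset V$.

\emph{We then move $N$.} Approximate $\mu'_{|V}$ by finitely many atoms in $V$, and take a fine grid whose walls have $\mu$-measure zero. The cubes that meet $N$ have arbitrarily small masses and arbitrarily small total volume. Some permutation of the cubes contained in $V$ therefore sends them near the atoms, in nearly the right proportions.

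On given compact subsets of the open cubes, any permutation is realized by a Hamiltonian isotopy $\psi_t$ supported in $V$. It suffices to exchange two adjacent cubes. This is done by a half-turn in one complex coordinate, generated as in lemma \ref{le:shrink} and cut off near the boundary of their union.

Let $H_t$ generate $\psi_t$. Discarding a little more mass, split the compact set that we are moving into tiny disjoint compact pieces. Choose a point $q_e$ in each piece, and cut-offs $\rho_e$ equal to $1$ near the pieces, with tiny disjoint supports. The Hamiltonian
\[
\sum_e(\rho_e\circ\psi_t^{-1})\big(H_t-H_t(\psi_t(q_e))\big)
\]
is as small as we wish, and its flow $\psi'$ agrees with $\psi$ on the pieces. Fix beforehand a cut-off $\chi(y)$, equal to $1$ near $0$ and supported in $(-\eps/2,\eps/2)$. Then $\psi'^{\,\chi}\in\cG(V,\eps/2)$, and it takes $\mu$ close to $\mu'$.\cqfd

Let $\mathcal M$ be the space of good measures, with a metric that induces the weak topology.

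\begin{lemma}\label{le:micro}
For $\mu\in\mathcal M$ and any neighbourhood $\cU$ of the identity in $\cG$, the closure of $\cU\mu$ is a neighbourhood of $\mu$ in $\mathcal M$.
\end{lemma}
\pf Using fine grids in finitely many charts, cover $X$ by Darboux cubes $V_1,\dots,V_N$ of diameter less than $\eps$. We can colour them, with a number of colours independent of $\eps$, so that cubes of the same colour are disjoint. List them colour by colour, and let $(\theta_i)$ be a subordinate partition of unity with no $\theta_i$ identically zero.

For small numbers $c_i$, the functions $\theta_i'=\theta_i(1+c_i-\sum_ec_e\theta_e)$ form another such partition, and
\[
\int\theta_i'\,d\mu'=\int\theta_i\,d\mu'+\sum_e(c_i-c_e)\int\theta_i\theta_e\,d\mu' .
\]
For $\mu'=\mu$, the last sum is the Laplacian of a connected weighted graph, because $X$ is connected and $\mu$ has full support. It is invertible on vectors of sum zero. So for all $\mu'\in\mathcal M$ close to $\mu$, we can solve $\int\theta_i'd\mu'=\int\theta_i\,d\mu$ for all $i$, with small $c_i$.

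The probability measures
\[
\mu_i=\sum_{e\leq i}\theta_e'\mu'+\sum_{e>i}\theta_e\mu
\]
go from $\mu$ to $\mu'$, and $\mu_{i-1}=\mu_i$ outside $V_i$. By lemma \ref{le:local}, we can choose $h_N,\dots,h_1$ in this order, with $h_i\in\cG(V_i,\eps)$ and $h_i\mu_{i-1}$ so close to $\mu_i$ that $h_N\cdots h_1\mu$ is as close to $\mu'$ as we wish. Thanks to the colouring, this product lies in $\cU$ if $\eps$ is small.\cqfd

We can now conclude. Let $O(\mu,\cU)$ be the interior in $\mathcal M$ of the closure of $\cU\mu$. It contains $\mu$, by lemma \ref{le:micro}. Let $\mu'\in O(\mu,\cG)$, and start with $h_0=h_0'=\id$ and $\cU_0=\cG$. Assuming that $h_i'\mu'\in O(h_i\mu,\cU_i)$, choose successively:
\begin{itemize}
\item a neighbourhood $\cU_i'$ of the identity such that $\cU_i'h_i'$ is within $2^{-i}$ of $h_i'$;
\item $h_{i+1}\in\cU_ih_i$ such that $h_{i+1}\mu$ lies in $O(h_i'\mu',\cU_i')$, within $2^{-i}$ of $h_i'\mu'$;
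\item a neighbourhood $\cU_{i+1}$ of the identity such that $\cU_{i+1}h_{i+1}$ is within $2^{-i}$ of $h_{i+1}$;
\item $h_{i+1}'\in\cU_i'h_i'$ such that $h_{i+1}'\mu'\in O(h_{i+1}\mu,\cU_{i+1})$.
\end{itemize}
The two sequences converge in $\cG$, and their limits satisfy $h\mu=h'\mu'$. The orbits of $\cG$ in $\mathcal M$ are therefore open. Since $\mathcal M$ is convex, there is only one orbit. The same proof applies with $\{|y|\leq1\}$ replaced by any thinner band.\cqfd

\end{document}
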